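\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Liouville theorem for fractional and degenerate diffusions]{On the Liouville theorem for fractional and degenerate parabolic equations with subcritical reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the nonnegative solutions of
$$
(P)\qquad \partial_t(u^\s)+\LL u=u^q\quad\text{in }\R^N\times\R,\qquad N\ge2.
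$$
Two families are treated:
\begin{enumerate}
\item $\LL=(-\Delta)^s$ with $0<s\le1$ and $0<\s\le 1$. This contains the fractional heat equation and the local and fractional porous medium equations.
\item $\LL=-\Delta_p$ and $\s=1$.
\end{enumerate}
We prove that $u\equiv0$ for every superlinear, Sobolev subcritical exponent $q$, without symmetry, decay or global boundedness assumptions. The range is sharp at the Sobolev exponent.

Universal pointwise estimates follow. In particular, blow-up in the Cauchy problem is of type I in the whole subcritical range.
\end{abstract}

\maketitle

\section{Introduction and motivations}

We are concerned with the equation
\begin{equation}\label{P}
\partial_t(u^\s)+\LL u=u^q,\qquad u\ge0\qquad\text{in }\R^N\times\R,
\end{equation}
where $N\ge2$ and one of the following holds:
\begin{itemize}
\item[(A)] $\LL=(-\Delta)^s$, $0<s\le1$, $0<\s\le1$. In this case we put $p=2$.
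\item[(B)] $\LL u=-\operatorname{div}(|\nabla u|^{p-2}\nabla u)$, $p>1$, $p\ne2$, $\s=1$. In this case we put $s=1$.
\end{itemize}
Let $p_s^*=Np/(N-ps)$ if $ps<N$, and $p_s^*=\infty$ otherwise. Throughout the paper we assume that
\begin{equation}\label{range}
\max\{1,p-1\}<q<p_s^*-1 .
\end{equation}
In the variables $v=u^\s$, $m=1/\s$, $\ell=mq$, case (A) reads
\begin{equation}\label{pme}
v_t+(-\Delta)^s v^m=v^\ell,\qquad m\ge1,\qquad m<\ell<m(2^*_s-1).
\end{equation}

Under \eqref{range} there are no positive steady states. The parabolic Liouville problem asks whether there are nontrivial solutions at all. Its interest comes from the work of Pol\'a\v cik, Quittner and Souplet \cite{PQS}: such a nonexistence theorem yields blow-up rates and decay rates with constants independent of the solution.

For the heat equation the problem is solved. Bidaut-V\'eron \cite{BV} covered $q<N(N+2)/(N-1)^2$, Pol\'a\v cik and Quittner \cite{PQ} covered radial solutions, and Quittner \cite{Q} reached the whole subcritical range. His proof uses the monotone functional of Giga and Kohn \cite{GK} in similarity variables.

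For the porous medium equation ($s=1$, $m>1$), Souplet \cite{So} proved nonexistence in the whole range \eqref{pme} for bounded radial solutions, by intersection comparison. Ammar and Souplet \cite{AS} derived universal bounds. Without symmetry these works leave the full range open. For this equation and for the $p$-Laplacian, the classical nonexistence results concern the Fujita ranges $\ell\le m+2/N$ and $q\le p-1+p/N$, see \cite{Ga}.

For the fractional heat equation ($s<1$, $m=1$), the Fujita range $q\le1+2s/N$ is due to Sugitani \cite{Su}. A formula of Giga--Kohn type was found in \cite{DSWW} for $s=1/2$, under restrictions on $N$ and $q$. Recently Guo, Ouyang and Xie \cite{GOX} reached the whole subcritical range for the space-time nonlocal operator $(\partial_t-\Delta)^s$, which is different from $\partial_t+(-\Delta)^s$.

To our knowledge, the full range \eqref{range} was open for every equation in (A) and (B) other than the heat equation. Our first result settles all of them.

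\begin{Theorem}\label{main}
Assume (A) or (B), and \eqref{range}. Then $u\equiv0$ is the only solution of \eqref{P} in the sense of Definition \ref{sol}.
\end{Theorem}

The statement is false for $q=p_s^*-1$, since the extremals of the Sobolev inequality then provide steady states. The second result is the corresponding local estimate, in which a perturbation is allowed.

\begin{Theorem}\label{univ}
Assume (A) or (B), and \eqref{range}. There are $\e_0,C>0$, depending only on $N,s,p,\s,q$, with the following property. Let $\Omega\subset\R^N$ be open, $0<T\le\infty$ and $K\ge0$. Let $u$ be a solution of
\begin{equation}\label{Pg}
\partial_t(u^\s)+\LL u=u^q+g
\end{equation}
in $\Omega\times(0,T)$, with $|g|\le\e_0u^q+K$. Then, for a.e. $(x,t)\in\Omega\times(0,T)$,
$$
u(x,t)\le C\Big(K^{\frac1q}+\operatorname{dist}(x,\partial\Omega)^{-\frac{ps}{q-p+1}}+t^{-\frac1{q-\s}}+(T-t)^{-\frac1{q-\s}}\Big).
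$$
The second term is omitted if $\Omega=\R^N$, and the last one if $T=\infty$.
\end{Theorem}

The proof resembles a scheme used by Abdellaoui, Attar and Bentifour \cite{AAB} for the fractional $p$-Laplacian with $L^1$ data; its local prototype is in \cite{B6}. In \cite{AAB}, the $L^1$ norm of the datum controls a Marcinkiewicz norm of the solution (Lemma 3.1 there). Powers of $1+u$ as test functions, with pointwise algebraic inequalities, then reduce a weighted Gagliardo integral to a Lebesgue norm below the Marcinkiewicz exponent (Lemma 3.2), a step that we adapt in Lemma \ref{gagl} below. Finally, a reaction of lower homogeneity is absorbed (Theorem 4.1).

Here the part of the $L^1$ datum is played by the dissipation $u^{\s-1}|u_t|^2$. We show that its integral controls $u$ in the Marcinkiewicz space of exponent $2q+1-\s$. The energy and the energy flux involve only smaller exponents, and they control the dissipation in turn. Hence the dissipation is bounded by a power less than one of itself, and so by a universal constant. By scaling it must vanish. No monotonicity formula is needed.

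The Marcinkiewicz bound is obtained differently from \cite{AAB}. It rests on the fact that a bound on the dissipation forces blow-up limits to be steady states. This idea goes back to Giga \cite{Gi}. It is central in \cite{Q}, the closest earlier work, where the dissipation is also used to count the regions in which the solution is large. We use as well the doubling argument of \cite{PQS}.

Section \ref{tools} contains the notion of solution and the results that we quote. In Section \ref{bounded} we exclude bounded solutions of \eqref{P}. Section \ref{general} completes the proofs of Theorems \ref{main} and \ref{univ} and gives the blow-up rates. A lemma of De Giorgi type is proved in the appendix.

\section{Functional setting and main tools}\label{tools}

Unless another dependence is indicated, $C$ and $c$ denote positive constants depending only on $N,s,p,\s,q$. We set
$$
\gamma=\frac{ps}{q-p+1},\qquad \kappa=\gamma(q-\s),\qquad \mu=\gamma(q+1)-N,\qquad q_1=2q+1-\s .
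$$
The upper bound in \eqref{range} says exactly that $\mu>0$. Note also that
\begin{equation}\label{expo}
\mu+N+\kappa=\gamma q_1 .
\end{equation}
For $z=(x,t)$ we use the cylinders
$$
Z_\rho=B_\rho\times(-\rho,\rho),\qquad Q_r(z)=B_r(x)\times(t-r^\kappa,t+r^\kappa),\qquad Q_r=Q_r(0).
$$

If $s<1$, let $d\nu=c_{N,s}|x-y|^{-N-2s}dx\,dy$, where $c_{N,s}$ is the constant in the definition of $(-\Delta)^s$. For a function $f$ write $\delta f=f(x)-f(y)$ and $\overline f=\frac12(f(x)+f(y))$, so that $\delta(f_1f_2)=\overline{f_1}\,\delta f_2+\overline{f_2}\,\delta f_1$. We put
$$
\EE(u,\varphi)=\frac12\iint\delta u\,\delta\varphi\,d\nu,\qquad T_R[u](t)=\int_{|y|>R}\frac{u(y,t)}{|y|^{N+2s}}\,dy .
$$
If $s=1$, we put $\EE(u,\varphi)=\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dx$ and $T_R[u]=0$.

\begin{Definition}\label{sol}
Let $J$ be an open interval and $g\in L^\infty_\loc(\Omega\times J)$. A function $u\ge0$ is a solution of \eqref{Pg} in $\Omega\times J$ if
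$$
u\in L^\infty_\loc(\Omega\times J)\cap L^p_\loc(J;W^{s,p}_\loc(\Omega))
$$
and, for all $\varphi\in C_0^\infty(\Omega\times J)$,
$$
-\iint u^\s\varphi_t\,dx\,dt+\int\EE(u,\varphi)\,dt=\iint(u^q+g)\varphi\,dx\,dt .
$$
If $s<1$, we require in addition that $u$ be defined and nonnegative on $\R^N\times J$, and that $\int u(y,\cdot)(1+|y|)^{-N-2s}dy\in L^1_\loc(J)$.
\end{Definition}

If $u$ is a solution, then so is
$$
u_{z_0,r}(x,t)=r^\gamma u(x_0+rx,\,t_0+r^\kappa t),
$$
with datum $r^{\gamma q}g(x_0+rx,t_0+r^\kappa t)$.

We use the standard chain rule in time, which follows from Steklov averaging and convexity (cf. \cite[Lemma 1.5]{AL}). Suppose that, locally, $w$ is bounded, $\partial_tw\in L^{p'}_tW^{-s,p'}_x+L^1$, and $\Phi'(w)\in L^p_tW^{s,p}_x$ for a convex function $\Phi\in C^1$. Then, for test functions $\varphi\ge 0$,
\begin{equation}\label{chain}
\langle\partial_tw,\Phi'(w)\varphi\rangle=-\iint\Phi(w)\varphi_t\,dx\,dt .
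\end{equation}

Two known theorems will be needed. The first is the elliptic Liouville theorem.

\begin{Theorem}\label{ell}
Under (A) or (B), and \eqref{range}, the only bounded nonnegative weak solution of $\LL u=u^q$ in $\R^N$ is $u\equiv0$.
\end{Theorem}

For $s=1$ this is due to Gidas and Spruck \cite{GS} and to Serrin and Zou \cite{SZ}. For $s<1$ see \cite{JLX,CLL}; a bounded weak solution is either zero or positive and smooth, by Schauder estimates and the strong maximum principle.

In case (B), condition \eqref{range} forces $p>2N/(N+2)$. We can therefore use the following result, see \cite[Chapters III, IV, VIII, IX]{DB} and also \cite{KM}.

\begin{Theorem}\label{reg}
Let $p>2N/(N+2)$, and let $u$ be a weak solution of $u_t-\Delta_pu=f$ in $Z_1$ with $|u|,|f|\le M$. Then $u$ and $\nabla u$ are H\"older continuous in $\overline{Z_{1/2}}$, with exponent and norms depending only on $N,p,M$.
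\end{Theorem}

Next come the algebraic tools. For $a,b\ge0$ and $0<\s\le1$,
\begin{gather}
(a-b)(a^{2-\s}-b^{2-\s})\ge\max\{a,b\}^{1-\s}(a-b)^2,\label{alg1}\\
\s(a-b)^2\le\max\{a,b\}^{1-\s}(a^\s-b^\s)(a-b).\label{alg2}
\end{gather}
Indeed, for $a>b$ the first follows from $b^{2-\s}\le a^{1-\s}b$, and the second from the mean value theorem. Expanding both sides, we also have
\begin{equation}\label{alg3}
\delta f\,\delta(\eta^2f)=|\delta(\eta f)|^2-f(x)f(y)|\delta\eta|^2 .
\end{equation}

\begin{Lemma}\label{cacc}
Assume (A). Let $u$ be a solution of \eqref{Pg} in $Z_3$ with $u,|g|\le M$ in $Z_3$ and $\int_{-2}^2T_3[u]\,dt\le M$. Then $\int_{-1}^1\|u\|^2_{W^{s,2}(B_1)}dt\le C(M)$.
\end{Lemma}

\begin{proof}
Test with $\eta^2\zeta u$, where $\eta\in C_0^\infty(B_2)$ and $\zeta\in C_0^\infty(-2,2)$ are cutoffs equal to $1$ on $B_1$ and $(-1,1)$. The right-hand side is bounded by $C(M)$, and so is the time term, by \eqref{chain}. By \eqref{alg3}, or its analogue for gradients,
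$$
\EE(u,\eta^2u)\ge\EE(\eta u,\eta u)-C(M)\big(1+T_3[u]\big).
$$
Integration in time gives the result.
\end{proof}

We shall localize in space with the integrable weight
$$
\phi(x)=(1+|x|^2)^{-\frac{N+2s}2},\qquad d\omega=\phi(x)\,dx\,dt .
$$
It satisfies $|\nabla\phi|\le C\phi$. If $s<1$, then for every $f\ge0$
\begin{equation}\label{weight}
\iint f(x)\frac{|\delta\phi|^2}{\overline\phi}\,d\nu\le C\int f\phi\,dx .
\end{equation}
For $|x-y|\le1$ this follows from $|\delta\phi|\le C\phi(x)|x-y|$. For $|x-y|>1$ we use $|\delta\phi|^2/\overline\phi\le4\overline\phi$ and
$$
\int_{|x-y|>1}\phi(y)|x-y|^{-N-2s}dy\le C\phi(x).
$$
The last bound holds because $\phi(y)\le C\phi(x)$ when $|x-y|\le|x|/2$, while the kernel is at most $C\phi(x)$ in the remaining region.

Finally, we recall two elementary facts. The first is the embedding of Marcinkiewicz spaces: on a set $X$ with $\omega(X)\le C$, and for $0<q_0<q_1$,
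\begin{equation}\label{marc}
\sup_{k>0}k^{q_1}\omega\big(X\cap\{G>k\}\big)\le A\quad\Longrightarrow\quad\int_XG^{q_0}d\omega\le C(q_0)A^{q_0/q_1}.
\end{equation}
The second is \cite[Lemma 6.1]{Giu}.

\begin{Lemma}\label{iter}
Let $D:[1,2]\to[0,\infty)$ be bounded and $A,b>0$. If
$$
D(\tau)\le\tfrac12D(\tau')+A(\tau'-\tau)^{-b}\qquad\text{for }1\le\tau<\tau'\le2,
$$
then $D(1)\le C(b)A$.
\end{Lemma}

\section{Nonexistence results: the case of bounded solutions}\label{bounded}

The goal of this section is the following particular case of Theorem \ref{main}.

\begin{Theorem}\label{bdd}
Every bounded solution of \eqref{P} vanishes identically.
\end{Theorem}

We first construct blow-up limits, and then estimate the dissipation.

\subsection{Blow-up limits}

In the nonlocal case, the values of $u$ far from a blow-up point have to be controlled. This is done by the test function method of \cite{MP}.

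\begin{Lemma}\label{tail}
Let $s<1$, and let $u$ be a solution of \eqref{Pg} in $Z_3$ with $|g|\le\frac12(1+u^q)$. Then $\int_{-1}^1T_2[u]\,dt\le C$.
\end{Lemma}

\begin{proof}
Take $0\le\eta,\zeta\le1$ as in the proof of Lemma \ref{cacc}, and fix an integer $b\ge q/(q-1)$. By convexity,
$$
(-\Delta)^s\eta^b\le b\eta^{b-1}(-\Delta)^s\eta\le C\eta^{b-1}.
$$
Moreover $(-\Delta)^s\eta^b(y)\le-c|y|^{-N-2s}$ for $|y|>2$. With $\varphi=(\eta\zeta)^b$ and $u^\s\le1+u$, we get
\begin{align*}
\frac12\iint u^q\varphi-C&\le\iint\big(-u^\s\varphi_t+u(-\Delta)^s\varphi\big)\\
&\le C\iint(1+u)(\eta\zeta)^{b-1}-c\int_{-1}^1T_2[u]\,dt .
\end{align*}
Since $(b-1)q\ge b$, Young's inequality bounds the first term on the right by $\frac12\iint u^q\varphi+C$.
\end{proof}

The next lemma is proved in the appendix.

\begin{Lemma}\label{DG}
Assume (A). For every $\theta\in(0,1)$ there is $\e_1>0$ with the following property. Let $R\ge4$, and let $u$ be a solution of \eqref{Pg} in $B_R\times(-3,3)$, with $u\le1$ and $|g|\le1$ there. If
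$$
\iint_{Z_2}u\,dx\,dt+\int_{-2}^2T_R[u]\,dt\le\e_1,
$$
then $u\le\theta$ a.e. in $Z_1$.
\end{Lemma}

\begin{Proposition}\label{blow}
Let $u_j$ be solutions of \eqref{Pg} in $Z_3$, with data $|g_j|\le\e_ju_j^q+1$ and $\e_j\to0$. Suppose that $\|u_j\|_{L^\infty(Z_1)}\to\infty$. Then, along a subsequence, there are points $z_j$ and numbers $r_j\to0$, $L_j\to\infty$ such that:
\begin{enumerate}[(i)]
\item $Q_{L_jr_j}(z_j)\subset Z_2$, and $U_j=(u_j)_{z_j,r_j}$ satisfies $U_j\le1$ in $Q_{L_j}$;
\item $U_j\to U$ in $L^1_\loc(\R^{N+1})$, where $U$ solves \eqref{P}, $U\le1$ and $U\not\equiv0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: choice of the points.} Let $a=\max\{1,1/\kappa\}$ and $M_j(\rho)=\|u_j\|_{L^\infty(Z_\rho)}$. Choose $\rho_j\in[1,2)$ with
$$
(2-\rho_j)^{a\gamma}M_j(\rho_j)\ge\frac12\sup_{1\le\rho<2}(2-\rho)^{a\gamma}M_j(\rho).
$$
Put $h_j=(2-\rho_j)/2$ and $\theta_0=2^{-a\gamma-1}$, and define $r_j$ by $r_j^{-\gamma}=M_j(\rho_j)/\theta_0$. Then
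$$
M_j(\rho_j+h_j)\le r_j^{-\gamma},\qquad (h_j^a/r_j)^\gamma\ge M_j(1)\to\infty .
$$
Thus $L_j=h_j^a/r_j\to\infty$ and $r_j\to0$.

Covering $\overline{Z_{\rho_j}}$ by finitely many cylinders, we find $z_j\in\overline{Z_{\rho_j}}$ such that $\|u_j\|_{L^\infty(Q_{r_j}(z_j))}\ge M_j(\rho_j)$. By the choice of $a$, we have $Q_{h_j^a}(z_j)\subset Z_{\rho_j+h_j}$. This proves (i), and also
\begin{equation}\label{nontriv}
\|U_j\|_{L^\infty(Z_1)}\ge\theta_0 .
\end{equation}
The datum in the equation of $U_j$ is bounded in modulus by $\e_jU_j^q+r_j^{\gamma q}$.

\emph{Step 2: case (B).} By Theorem \ref{reg}, a subsequence of $U_j$ converges locally uniformly, together with the spatial gradients. Hence (ii) follows from \eqref{nontriv}.

\emph{Step 3: case (A).} Fix $R\ge1$. If $s<1$ and $j$ is large, Lemma \ref{tail} applies to $(U_j)_{0,R}$ and gives
\begin{equation}\label{far}
\int_{-R^\kappa}^{R^\kappa}T_{2R}[U_j]\,dt\le CR^{\kappa-2s-\gamma}=CR^{-\gamma\s}.
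\end{equation}
By (i), \eqref{far} and Lemma \ref{cacc}, the sequence $U_j$ is bounded in $L^2_\loc(\R;W^{s,2}_\loc(\R^N))$.

Let $\varrho_\lambda$ be a family of mollifiers in $x$. Since $|a_1^\s-a_2^\s|\le|a_1-a_2|^\s$, on each compact set
$$
\lim_{\lambda\to0}\limsup_{j\to\infty}\|U_j^\s-\varrho_\lambda*U_j^\s\|_{L^1}=0 .
$$
For fixed $\lambda$, the equation and \eqref{far} show that $\varrho_\lambda*U_j^\s$ is bounded in $W^{1,1}_\loc(\R^{N+1})$. Therefore a subsequence of $U_j^\s$, and hence of $U_j$, converges in $L^1_\loc$. The limit $U$ lies in $L^2_\loc(\R;W^{s,2}_\loc)$ and satisfies $0\le U\le1$.

By \eqref{far}, the contribution of $\{|y|>2R\}$ to $\iint U_j(-\Delta)^s\varphi$ is small for large $R$, uniformly in large $j$. So $U$ solves \eqref{P}.

If $U\equiv0$, then \eqref{far} and Lemma \ref{DG} with $\theta=\theta_0/2$ contradict \eqref{nontriv} for large $j$.
\end{proof}

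\subsection{The dissipation as an $L^1$ datum}

In this subsection $u$ is a solution of \eqref{P} with $u\le M<\infty$. The constants $C$ do \emph{not} depend on $M$.

By Lemma \ref{cacc} and Theorem \ref{reg}, the $L^p_tW^{s,p}_x$ norm of $u$ on a unit cylinder is bounded independently of its center. In case (B), $\nabla u$ is bounded. Hence the weighted energies below are finite. Test functions containing the factor $\phi$ are admissible: multiply them by a cutoff $\chi(x/R)$ and let $R\to\infty$, using \eqref{weight} and dominated convergence.

Let $S_\tau=\R^N\times(-\tau,\tau)$, and define
$$
I(\tau)=\begin{cases}
\displaystyle\int_{-\tau}^\tau\iint(1+u(x,t))^{1-\s}|\delta u|^2\,\overline\phi\,d\nu\,dt,& s<1,\\[3mm]
\displaystyle\int_{S_\tau}(1+u)^{1-\s}\big(|\nabla u|^p+|\nabla u|^{2(p-1)}\big)d\omega,& s=1.
\end{cases}
$$
We also set
$$
\begin{array}{lll}
G=u,& q_0=q+2-\s&\text{in case (A)},\\[1mm]
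G=u+|\nabla u|^{\frac p{q+1}},& q_0=(q+1)\max\{1,\frac{2(p-1)}p\}&\text{in case (B)}.
\end{array}
$$
In both cases $G$ scales like $u$, and the lower bound in \eqref{range} gives
\begin{equation}\label{gap}
q+1\le q_0<q_1 .
\end{equation}
Given $\tau\ge1$ and $0<h\le1$, we denote by $\zeta\in C_0^\infty(-\tau-h,\tau+h)$ a function with $0\le\zeta\le1$, $\zeta=1$ on $(-\tau,\tau)$ and $|\zeta'|\le2/h$.

\begin{Lemma}\label{gagl}
For $\tau\ge1$ and $0<h\le1$,
$$
I(\tau)+\int_{S_\tau}u^{q+1}d\omega\le\frac Ch\int_{S_{\tau+h}}(1+G)^{q_0}d\omega .
$$
\end{Lemma}

\begin{proof}
In case (B) the inequality holds pointwise for the integrands. In case (A) only $I(\tau)$ has to be estimated. Put $w=1+u$ and test with $\zeta\phi\,w^{2-\s}$.

The reaction term is at most $\int\zeta w^{q_0}d\omega$. By \eqref{chain}, the time term equals $-\int\zeta'\Psi(u)\,d\omega$, where
$$
0\le\Psi(u)=\int_0^u\s\xi^{\s-1}(1+\xi)^{2-\s}d\xi\le w^2 .
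$$
If $s<1$, let $W=\max\{w(x),w(y)\}$. By \eqref{alg1} and Young's inequality,
\begin{align*}
\delta u\,\delta(\phi w^{2-\s})&\ge\overline\phi\,W^{1-\s}|\delta u|^2-W^{2-\s}|\delta u||\delta\phi|\\
&\ge\frac12\overline\phi\,W^{1-\s}|\delta u|^2-\frac12W^{3-\s}\frac{|\delta\phi|^2}{\overline\phi}.
\end{align*}
By symmetry and \eqref{weight}, the integral of the last term against $d\nu$ is at most $C\int w^{3-\s}\phi\,dx$. If $s=1$, we have in the same way
$$
\nabla u\cdot\nabla(\phi w^{2-\s})\ge\tfrac12\phi w^{1-\s}|\nabla u|^2-C\phi w^{3-\s}.
$$
Since $2\le3-\s\le q_0$, the lemma follows.
\end{proof}

When $u_t\in L^2_\loc$, we have $u_t=0$ a.e. on $\{u=0\}$. We then define
$$
H[u]=u^{\s-1}|u_t|^2\chi_{\{u>0\}},\qquad D(\tau)=\int_{S_\tau}H[u]\,d\omega .
$$
The density $H[u]$ scales like $u^{q_1}$. Hence, by \eqref{expo},
\begin{equation}\label{scaleH}
\iint_{Q_L}H[u_{z,r}]=r^\mu\iint_{Q_{Lr}(z)}H[u].
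\end{equation}

\begin{Lemma}\label{diss}
We have $u_t\in L^2_\loc(\R^{N+1})$. For $\tau\ge1$ and $0<h\le1$,
$$
D(\tau)\le\frac Ch\Big(I(\tau+h)+\int_{S_{\tau+h}}u^{q+1}d\omega\Big)<\infty .
$$
\end{Lemma}

\begin{proof}
We use the exponential mollification in time, as in \cite{KL}:
$$
v(x,t)=\int_0^\infty e^{-\xi}u(x,t-\e\xi)\,d\xi,\qquad v_t=\frac{u-v}\e,\qquad0\le v\le M .
$$
Let $\mathcal W(f)=\frac14\iint|\delta f|^2\overline\phi\,d\nu$ if $s<1$, and $\mathcal W(f)=\frac1p\int|\nabla f|^p\phi\,dx$ if $s=1$. As $\e\to0$, we have $v\to u$ in $L^b(S_{\tau+h},\omega)$ for all finite $b$, and $\int_{-\tau-h}^{\tau+h}\mathcal W(v-u)\,dt\to0$.

Put $H_\e=\e^{-2}(u^\s-v^\s)(u-v)\ge0$ and $V=\max\{u,v\}$. By \eqref{alg2} and the mean value theorem,
\begin{equation}\label{He}
\s|v_t|^2\le V^{1-\s}H_\e,\qquad0\le(u^q-v^q)v_t\le\frac q\s M^{q-\s}\e H_\e .
\end{equation}
We test the equation with $\zeta^2\phi v_t=\e^{-1}\zeta^2\phi(u-v)$ and examine the three terms.

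\emph{Time derivative.} For the part containing $u$ we use \eqref{chain}, and for the part containing $v$ we integrate by parts. Subtracting $0=\frac1{\e(\s+1)}\int\partial_t(\zeta^2v^{\s+1})\,d\omega$, we obtain
$$
\langle\partial_tu^\s,\zeta^2\phi v_t\rangle=\int\zeta^2H_\e\,d\omega-\frac2\e\int\zeta\zeta'\,\mathfrak b\,d\omega,\qquad\mathfrak b=\int_v^u(u^\s-\xi^\s)\,d\xi .
$$
Since $0\le\mathfrak b\le\e^2H_\e$, this is at least
$$
\frac34\int\zeta^2H_\e\,d\omega-4\int(\zeta')^2(u^\s-v^\s)(u-v)\,d\omega .
$$
The last integral tends to $0$ with $\e$.

\emph{Diffusion.} If $s<1$, then by symmetry
$$
\EE(u,\phi v_t)=\frac12\iint\overline\phi\,\delta u\,\delta v_t\,d\nu+\frac12\iint\delta u\,\delta\phi\,v_t(x)\,d\nu .
$$
Since $(\delta u-\delta v)\,\delta v_t=\e|\delta v_t|^2\ge0$, the first term is at least $\frac d{dt}\mathcal W(v)$. By \eqref{He}, Young's inequality and \eqref{weight}, the modulus of the second is at most
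$$
\frac14\int H_\e\phi\,dx+CF_\e,\qquad F_\e=\iint V(x)^{1-\s}|\delta u|^2\,\overline\phi\,d\nu .
$$
If $s=1$, the monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ gives
$$
|\nabla u|^{p-2}\nabla u\cdot\nabla v_t\ge\frac1p\partial_t|\nabla v|^p .
$$
Since $|\nabla\phi|\le C\phi$, the same two bounds hold, now with $F_\e=\int V^{1-\s}|\nabla u|^{2(p-1)}\phi\,dx$. In both cases
$$
\int\zeta^2\EE(u,\phi v_t)\,dt\ge-\frac14\int\zeta^2H_\e\,d\omega-\frac Ch\int_{-\tau-h}^{\tau+h}\big(\mathcal W(v)+F_\e\big)dt .
$$
By dominated convergence, the upper limit of the last integral as $\e\to0$ is at most $CI(\tau+h)$.

\emph{Reaction.} We write $u^q=v^q+(u^q-v^q)$, integrate the first part by parts and use \eqref{He} for the second. For $\e$ small, depending on $M$, this gives
$$
\int\zeta^2u^qv_t\,d\omega\le\frac Ch\int_{S_{\tau+h}}v^{q+1}d\omega+\frac14\int\zeta^2H_\e\,d\omega .
$$

Combining the three estimates,
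$$
\limsup_{\e\to0}\int_{S_\tau}H_\e\,d\omega\le\frac Ch\Big(I(\tau+h)+\int_{S_{\tau+h}}u^{q+1}d\omega\Big).
$$
By \eqref{He}, $v_t$ is bounded in $L^2(S_\tau,\omega)$. Hence $u_t$ belongs to this space and $v_t\rightharpoonup u_t$ there. For $\lambda>0$, the factor $(V+\lambda)^{(\s-1)/2}$ is bounded and converges in measure. So weak lower semicontinuity and \eqref{He} give
$$
\s\int_{S_\tau}(u+\lambda)^{\s-1}|u_t|^2d\omega\le\liminf_{\e\to0}\int_{S_\tau}H_\e\,d\omega .
$$
It remains to let $\lambda\downarrow0$.
\end{proof}

We now prove the estimate in the opposite direction: the dissipation controls the solution.

\begin{Lemma}\label{epsreg}
There is a constant $C_*$, independent of $u$, with the following property. If $z\in\R^{N+1}$, $r>0$ and $r^\mu\iint_{Q_r(z)}H[u]\le1$, then $G\le C_*r^{-\gamma}$ a.e. in a neighborhood of $z$.
\end{Lemma}

\begin{proof}
We first claim that $\iint_{Z_2}H[u]\le1$ implies $u\le C$ in $Z_1$. Otherwise there are bounded solutions $u_j$ of \eqref{P} with $\iint_{Z_2}H[u_j]\le1$ and $\|u_j\|_{L^\infty(Z_1)}\to\infty$. Let $U_j$ and $U$ be given by Proposition \ref{blow}. Since $U_j\le1$ in $Q_{L_j}$ and $\s\le1$, formula \eqref{scaleH} yields
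$$
\iint_{Q_{L_j}}|\partial_tU_j|^2\le\iint_{Q_{L_j}}H[U_j]\le r_j^\mu\to0 .
$$
So $U$ is a nontrivial bounded steady state. This contradicts Theorem \ref{ell} and proves the claim. Using Theorem \ref{reg} in case (B), we also get $G\le C$ in $Z_{1/2}$.

Now fix $\Lambda\ge1$ such that $Z_2\subset Q_\Lambda$. By \eqref{scaleH}, the claim applies to $u_{z,r/\Lambda}$. Scaling back proves the lemma.
\end{proof}

\begin{Lemma}\label{weak}
For $1\le\tau<\tau+h\le2$ and every $k>0$,
$$
k^{q_1}\,\omega\big(S_\tau\cap\{G>k\}\big)\le C\big(D(\tau+h)+h^{-\gamma q_1/\kappa}\big).
$$
\end{Lemma}

\begin{proof}
If $k<C_*h^{-\gamma/\kappa}$, it is enough to use $\omega(S_2)\le C$. Otherwise write $k=C_*r^{-\gamma}$, so that $r^\kappa\le h$ and $r\le1$. By Lemma \ref{epsreg}, almost every $z$ with $G(z)>k$ satisfies $r^\mu\iint_{Q_r(z)}H[u]>1$. The weight $\phi$ takes comparable values at points within distance $1$. Hence, by Fubini's theorem,
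$$
\omega\big(S_\tau\cap\{G>k\}\big)\le r^\mu\int_{S_\tau}\Big(\iint_{Q_r(z)}H[u]\Big)d\omega(z)\le Cr^{\mu+N+\kappa}D(\tau+h).
$$
By \eqref{expo}, $r^{\mu+N+\kappa}=(C_*/k)^{q_1}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{bdd}.}
Let $1\le\tau<\tau'\le2$ and $h=(\tau'-\tau)/3$. We apply in turn Lemma \ref{diss}, Lemma \ref{gagl}, and Lemma \ref{weak} together with \eqref{marc}. This gives
$$
D(\tau)\le\frac C{h^2}\int_{S_{\tau+2h}}(1+G)^{q_0}d\omega\le\frac C{h^2}\big(D(\tau')+h^{-\gamma q_1/\kappa}\big)^{q_0/q_1}.
$$
By \eqref{gap}, $q_0/q_1<1$. Young's inequality then yields
$$
D(\tau)\le\tfrac12D(\tau')+C(\tau'-\tau)^{-b}
$$
for some $b>0$ depending only on $N,s,p,\s,q$. Since $D(2)<\infty$, Lemma \ref{iter} gives $D(1)\le C$. In particular
$$
\iint_{Q_1}H[u]\le C,
$$
with the same constant for all bounded solutions of \eqref{P}.

We apply this bound to $u_{0,R}$. By \eqref{scaleH},
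$$
\iint_{Q_R}H[u]\le CR^{-\mu}\qquad\text{for all }R>0 .
$$
Since $\mu>0$, letting $R\to\infty$ shows that $u_t=0$. By Theorem \ref{ell}, $u\equiv0$. \qed

\section{Problem with a perturbed reaction: Proofs of Theorems \ref{main} and \ref{univ}}\label{general}

\noindent{\bf Proof of Theorem \ref{univ}.}
We claim that there are $\e_0,C>0$ such that every solution of \eqref{Pg} in $Z_3$ with $|g|\le\e_0u^q+1$ satisfies $u\le C$ in $Z_1$. If not, there are solutions $u_j$ with $|g_j|\le j^{-1}u_j^q+1$ and $\|u_j\|_{L^\infty(Z_1)}\ge j$. Proposition \ref{blow} then produces a nontrivial bounded solution of \eqref{P}, against Theorem \ref{bdd}.

Now let $u$ be as in the statement, and let $z=(x,t)\in\Omega\times(0,T)$ be a Lebesgue point of $u$. Put
$$
r=\min\Big\{K^{-\frac1{\gamma q}},\ \frac{\operatorname{dist}(x,\partial\Omega)}3,\ \Big(\frac t3\Big)^{\frac1\kappa},\ \Big(\frac{T-t}3\Big)^{\frac1\kappa}\Big\},
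$$
ignoring infinite entries. Then $u_{z,r}$ is a solution in $Z_3$ whose datum is bounded in modulus by $\e_0u_{z,r}^q+1$. Hence $u(z)\le Cr^{-\gamma}$. Since $\gamma/\kappa=1/(q-\s)$, this is the asserted estimate. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}.}
Apply Theorem \ref{univ} to $u(x,t-n)$, with $\Omega=\R^N$, $T=\infty$ and $K=0$. It gives $u(x,t)\le C(t+n)^{-1/(q-\s)}$ for a.e. $(x,t)$ with $t>-n$. Letting $n\to\infty$, we obtain $u\equiv0$. \qed

\medskip

In the usual variables, Theorem \ref{univ} has the following form for the Cauchy problem.

\begin{Corollary}
Let $0<T\le\infty$.
\begin{enumerate}
\item Let $0<s\le1$, and let $m,\ell$ be as in \eqref{pme}. Every solution of $v_t+(-\Delta)^sv^m=v^\ell$ in $\R^N\times(0,T)$ satisfies, for a.e. $t$,
$$
\|v(t)\|_{L^\infty(\R^N)}\le C\big(t^{-\frac1{\ell-1}}+(T-t)^{-\frac1{\ell-1}}\big).
$$
\item Let $\max\{1,p-1\}<q<p_1^*-1$. Every solution of $u_t-\Delta_pu=u^q$ in $\R^N\times(0,T)$ satisfies the same estimate, with $q$ in place of $\ell$.
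\end{enumerate}
\end{Corollary}

Thus blow-up is of type I, and global solutions decay at a universal rate. The spatially constant solutions show that the blow-up exponent cannot be improved.

\begin{Remark}
\rm
\begin{enumerate}
\item Theorem \ref{univ} covers every continuous reaction $f(u)$ with $f(\xi)/\xi^q\to1$ as $\xi\to\infty$, plus a bounded datum. Indeed, $|f(\xi)-\xi^q|\le\e_0\xi^q+K$ for some $K$.
\item For $s=\s=1$ and $p=2$, the argument gives another proof of Quittner's Liouville theorem \cite{Q}. That case is not new.
\item We do not treat estimates up to $\partial\Omega$, the fast diffusion range $\s>1$, or operators with both $s<1$ and $p\ne2$.
\end{enumerate}
\end{Remark}

\section{Appendix}
\subsection{A lemma of De Giorgi type}

We prove Lemma \ref{DG}. The tail is only integrable in time. As in Kassmann and Weidner \cite{KW}, we absorb it into a time dependent level.

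\medskip

\noindent{\bf Proof of Lemma \ref{DG}.}
Let $\tilde u=u\chi_{B_R}$ and
$$
\lambda(t)=2^{N+2s}c_{N,s}\int_{-2}^tT_R[u]\,d\tau,
$$
with $\lambda=0$ if $s=1$. For $|x|<2$ and $|y|>R$ we have $|x-y|\ge|y|/2$. Therefore $w=\tilde u^\s-\lambda$ satisfies
\begin{equation}\label{sub}
\partial_tw+(-\Delta)^s\tilde u\le2\qquad\text{in }Z_2,
\end{equation}
and the left-hand side is an integrable function. Put $k=\theta^\s/3$, and take $\e_1$ so small that $\lambda\le k$. In the rest of the proof the constants may depend on $\theta$, but not on $R$. Define
$$
k_j=(2-2^{-j})k,\quad w_j=(w-k_j)_+,\quad\rho_j=1+2^{-j},\quad Y_j=|Z_{\rho_j}\cap\{w_j>0\}| .
$$
Let $\eta\in C_0^\infty(B_{\rho_j})$ and $\zeta\in C_0^\infty(-\rho_j,\rho_j)$ take values in $[0,1]$, with $\eta\zeta=1$ on $Z_{\rho_{j+1}}$ and derivatives bounded by $C2^j$.

Set $c_0=k^{(1-\s)/\s}$. For $s<1$ we claim that
\begin{equation}\label{point}
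\delta\tilde u\,\delta(\eta^2w_j)\ge c_0|\delta(\eta w_j)|^2-\s^{-1}w_j(x)w_j(y)|\delta\eta|^2 .
\end{equation}
Where $w_j>0$ we have $k^{1/\s}\le\tilde u\le1$. There are three cases.
\begin{itemize}
\item If $w_j(x)$ and $w_j(y)$ are both positive, then $\delta\tilde u=\beta\,\delta w_j$ with $c_0\le\beta\le1/\s$, by the mean value theorem. So \eqref{point} follows from \eqref{alg3}.
\item If exactly one is positive, say $w_j(x)$, then $\delta\tilde u\ge\tilde u(x)-(\lambda+k_j)^{1/\s}\ge c_0w_j(x)$. This again gives \eqref{point}.
\item If both vanish, there is nothing to prove.
\end{itemize}
For $s=1$, the same reasoning gives
$$
\nabla u\cdot\nabla(\eta^2w_j)\ge c_0|\nabla(\eta w_j)|^2-\s^{-1}w_j^2|\nabla\eta|^2 .
$$
Since $0\le w_j\le1$, in both cases
$$
\EE(\tilde u,\eta^2w_j)\ge c_0\,\EE(\eta w_j,\eta w_j)-C4^j\,|B_{\rho_j}\cap\{w_j(\cdot,t)>0\}| .
$$

We test \eqref{sub} with $\eta^2\zeta^2w_j$ up to an arbitrary time and use \eqref{chain}. For $f=\eta\zeta w_j$ this yields
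$$
\operatorname*{ess\,sup}_t\int f^2dx+\int\EE(f,f)\,dt\le C4^jY_j .
$$
By the Gagliardo--Nirenberg inequality
$$
\int|f|^{2+4s/N}dx\le C\Big(\int f^2dx\Big)^{2s/N}\EE(f,f),
$$
we obtain $\iint f^{2+4s/N}\le C(4^jY_j)^{1+2s/N}$. On the set whose measure is $Y_{j+1}$ we have $f\ge2^{-j-1}k$. Hence
$$
Y_{j+1}\le C^{j+1}Y_j^{1+2s/N},\qquad Y_0\le k^{-1/\s}\e_1 .
$$
If $\e_1$ is small enough, then $Y_j\to0$. Thus $w\le2k$ a.e. in $Z_1$, and therefore $u^\s\le3k=\theta^\s$ there. \qed

\end{document}
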